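\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{propose}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
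\newcommand{\sz}{\operatorname{size}}

\begin{document}
\title{Heights and linear relations on commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the linear relations among algebraic points of a commutative algebraic group, modulo its largest semi-abelian subvariety, by a power of their exponential heights. The bound is uniform in families and does not involve the degree of the points. It determines the order of magnitude of the height of torsion points on every connected commutative group. We deduce that the order, the degree and the height of a linear differential equation over $\Qb(z)$ bound the degree of its Galois group. In a family with any number of parameters, the parameters of bounded height at which this group drops are not Zariski dense.
\end{abstract}
\maketitle

\section*{Introduction}
The integer relations among algebraic points $x_1,\dots,x_r$ of a commutative algebraic group form a lattice. Masser \cite{Ma} showed how to bound its generators in terms of the heights of the points and of their field of definition. On a torus or an abelian variety the field cannot be left out, because the torsion points have bounded height. Vector extensions behave differently. Cohen \cite{Co} found that the height is unbounded on the torsion of a non-split extension of an elliptic curve by $\Ga$, and Chambert-Loir \cite{CL} studied the heights of torsion points on the universal extension of an abelian variety. This leaves the problem of deciding, for an arbitrary group, which relations are controlled by the height alone. The answer is that all of them are, once the semi-abelian subvarieties have been divided out.

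\subsection{Results}
Let $G^{\sa}$ denote the largest semi-abelian subvariety of a connected commutative algebraic group $G$ over $\Qb$. It is zero for the universal vector extension of an abelian variety. Heights are logarithmic and normalized to be at least $1$.

\subsubsection*{ }
Our main result, Theorem \ref{main}, says that the lattice of all $a\in\Z^r$ with $\sum a_ix_i\in G^{\sa}$ has a basis whose vectors satisfy
\[\log|a|\le C\max_i h(x_i).\]
The group $G$ may vary in an algebraic family, and $C$ depends only on $r$, the family and the choice of $h$. Neither $G^{\sa}$ nor the shape of the bound can be improved, see \ref{optimal}.

In particular, if a torsion point $x$ of a fixed group has order $q$ modulo $G^{\sa}$, then $h(x)$ is comparable to $1+\log q$, see \ref{torsion}. This corollary overlaps with \cite{Co} and \cite{CL}, and we claim no novelty for its upper bound. We know of no earlier lower bound that is uniform in the group, nor of an earlier form of the theorem for $r>1$. Another consequence is that the points of height at most $T$ in any subgroup of rank $r$ lie in at most $e^{CT}$ cosets of $G^{\sa}$, see \ref{count}.

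\subsubsection*{ }
The proof is archimedean. A very long relation would produce a point with many multiples close to the maximal compact subgroup at all infinite places, and with tiny N\'eron--Tate height. Near this subgroup, most sections of a high power of an ample bundle are small (\ref{schwarz}). An interpolation determinant in the manner of Laurent \cite{La} then puts the multiples on a hypersurface, and a zero estimate of the usual kind \cite{Ph} puts one of them in a smaller subgroup. The maximal compact subgroup also appears in \cite{CMZ}. Evaluating such sections at torsion points is the basic operation of Mochizuki's Hodge--Arakelov theory of elliptic curves \cite{Mo}.

\subsubsection*{ }
Applied to line bundles with a meromorphic connection, the theorem bounds the integer combinations of given differentials on a curve that are logarithmic (\ref{abel}). This leads to differential Galois groups. Zannier \cite[p.~550]{Za} asked for which parameters the solutions of a family of equations become simpler than the generic ones. Feng and Wibmer \cite{FW}, extending Hrushovski \cite{Hr}, proved that the Galois group can drop only where certain sections of $\Ga$ or of a Jacobian become dependent. The second condition may hold on a Zariski dense set of bounded height.

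We show that the parameters of bounded height at which the group really drops are never Zariski dense (\ref{special}). For a connected generic group this follows from \cite{FW}, since no Jacobian is then needed. The disconnected case is the one that requires Theorem \ref{main}. It follows that the Galois groups of equations of bounded order, degree and height have bounded degree, whatever number fields the coefficients generate (\ref{bounded}).

\subsection{Perspectives}
We have not computed the constants. It would be of interest to find the best $C$ for a natural height on a universal extension. Corollary \ref{bounded} is only qualitative, and we do not know how fast the best bound grows with the height.

\subsection{Notations}
Varieties are reduced and separated of finite type over $\Qb$, and points are $\Qb$-points unless another field is named. A \emph{height} on a variety is obtained by partitioning it into finitely many locally closed subsets of projective spaces and setting $h=1+{}$the absolute logarithmic Weil height. For a morphism $\varphi$ one has $h\circ\varphi\ll h$, and also $h\ll h\circ\varphi$ if $\varphi$ has finite fibres. Thus any two heights are comparable.

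To \emph{shrink} an irreducible variety $S$ is to replace it by an irreducible affine variety with a dominant quasi-finite morphism to $S$. A set of points of $S$ is \emph{sparse} if, for every $T$, its points of height at most $T$ are not Zariski dense. Finite unions of sparse sets are sparse, and sparseness can be checked after shrinking. A \emph{family of groups} is a smooth separated commutative group scheme of finite type, with connected fibres, over a variety.

The letter $v$ runs over the places of a number field $K$ containing all the data at hand. The absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $\C_v$ is the completed algebraic closure of $K_v$. Vectors over $\C_v$ carry the maximum norm. Sums over $v$ are weighted by $[K_v:\Q_v]/[K:\Q]$, so they do not change when $K$ grows, and the infinite places have total weight $1$.

\section{Vector extensions in families}

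\subsection{Standard families}
We first fix coordinates.

\begin{defn}
A \emph{standard family} over an irreducible affine variety $S$ consists of:
\begin{itemize}
\item an extension $0\to U\to\cG\xrightarrow{\pi}\cA\to0$ of an abelian scheme of relative dimension $g\ge1$ by $U=\Ga^d$, with $d\ge1$;
\item a symmetric, rigidified, relatively ample line bundle $L$ on $\cA$, and finitely many sections $\theta_i$ generating it;
\item sections $f_i\in H^0(\cG,\pi^*L)^d$ such that $f_i(x+t)=f_i(x)+t\,\theta_i(\pi x)$ for $t\in U$.
\end{itemize}
\end{defn}

\begin{lemma}\label{reduce}
Let $\cG$ be a family of groups over an irreducible $S$. After shrinking $S$, there is a homomorphism to a standard family $\cG'$ such that $\cG_s^{\sa}$ is the inverse image of $(\cG'_s)^{\sa}$ for every $s$.
\end{lemma}
\begin{proof}
Apply Chevalley's theorem to the geometric generic fibre and spread out. We obtain a subtorus $\mathcal T$ such that $\cG/\mathcal T$ is an extension of an abelian scheme by a power of $\Ga$. The group $\cG_s^{\sa}$ is the inverse image of the largest abelian subvariety of $\cG_s/\mathcal T_s$. Let $\cG'$ be the product of $\cG/\mathcal T$ with $\Ga$ and a fixed elliptic curve, so that $g,d\ge1$.

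On the generic fibre of its abelian quotient take a very ample symmetric bundle with a basis of sections $\theta_i$. The $U$-torsor $\cG'$ is trivial over the affine open set $\theta_i\ne0$, so it has a $U$-equivariant function $u_i$ with values in $U$ there. For large $e$ all the $\theta_i^eu_i$ extend to global sections. Replace the bundle and the $\theta_i$ by their $e$-th powers and spread out again.
\end{proof}

Until the end of \S\ref{secsmall} we fix a standard family and put $n=g+d$. Implied constants and the constants $C_1,C_2,C_3$ depend only on the family and the chosen heights. We write $G$ and $A$ for the fibres at a point $s$. Here $G^{\sa}$ is an abelian variety.

\subsection{Local bounds}
Give $L$ on $A$ its canonical metrics $\|\cdot\|_v$, see \cite[\S9.5]{BG}. The isomorphisms $[m]^*L\cong L^{m^2}$ are isometries. The N\'eron--Tate height of $a\in A$ is $\hat h(a)=-\sum_v\log\|e\|_v$, for any non-zero $e\in L_a$. For $x\in G(\C_v)$ put
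\[u_v(x)=f_i(x)/\theta_i(\pi x)\in\C_v^d,\]
where $i$ is the least index for which $\|\theta_i(\pi x)\|_v$ is maximal.

\begin{lemma}\label{local}
There are numbers $c_v\ge1$, almost all equal to $1$, with $\sum_v\log c_v\ll h(s)$, such that for all $x,y\in G(\C_v)$:
\begin{itemize}
\item[(a)] $c_v^{-1}\le\max_i\|\theta_i(\pi x)\|_v\le c_v$;
\item[(b)] $|u_v(x+y)-u_v(x)-u_v(y)|_v\le c_v$;
\item[(c)] $\|f_i(x)-u_v(x)\theta_i(\pi x)\|_v\le c_v$ for every $i$.
\end{itemize}
\end{lemma}
\begin{proof}
Embed $S$ as a closed subset of an affine space. We use the following principle. Let $X\to S$ be projective, let finitely many sections $\tau_\alpha$ generate a line bundle on $X$, and let $\varphi$ be regular on the open set $\tau_0\neq0$. The functions $\tau_\alpha/\tau_0$ map this open set properly to an affine space over $S$, so $\varphi$ is integral over $\cO(S)[\tau_\alpha/\tau_0]$. Hence, wherever all $|\tau_\alpha/\tau_0|_v\le1$, we have
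\[|\varphi|_v\le\gamma_v\max(1,|s|_v)^e.\]
Here $e$ and the $\gamma_v$ depend only on an integral equation for $\varphi$, and $\gamma_v=1$ above almost all primes.

For (a), consider the metric on $L$ in which $\max_i\|\theta_i\|=1$. Each of the systems $([2]^*\theta_i)$ and $(\theta_i^4)$ generates $[2]^*L\cong L^4$. The principle therefore bounds the ratio of the two induced metrics in both directions, and Tate's telescoping series gives (a).

For (b), put $u_i=f_i/\theta_i$. The function $u_{i''}(x+y)-u_i(x)-u_{i'}(y)$ is invariant under $U\times U$. It descends to the open subset of $\cA\times_S\cA$ where $\theta_i(a)\theta_{i'}(b)\theta_{i''}(a+b)\ne0$, and these products generate a line bundle. For (c), the function $(f_i-u_{i'}\theta_i)/\theta_{i'}$ descends to the set $\theta_{i'}\ne0$; apply the principle and then (a).
\end{proof}

For $x\in G(\Qb)$, the sum $\sum_v\log^+|u_v(x)|_v$ is at most the Weil height of the projective point $[\theta:f](x)$ formed by the $\theta_i$ and the components of the $f_i$. Together with (a), this gives
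\begin{equation}\label{global}
h(s)+\hat h(\pi x)+\sum_v\log^+|u_v(x)|_v\ll h(x).
\end{equation}

\subsection{Finite places}
For finite $v$ put $\mu_v(x)=\max(c_v,|u_v(x)|_v)$.

\begin{lemma}\label{finite}
For $a_i\in\Z$, $x_i\in G(\C_v)$ and $z\in G^{\sa}(\C_v)$ we have
\[\mu_v\Big(z+\sum a_ix_i\Big)\le\max_i\mu_v(x_i).\]
\end{lemma}
\begin{proof}
By \ref{local}(b), $u_v$ is a homomorphism modulo the ball of radius $c_v$. It is bounded on the projective variety $G^{\sa}$, by the principle above. Since $G^{\sa}(\C_v)$ is divisible by all powers of the residue characteristic, the homomorphism vanishes on it.
\end{proof}

\subsection{Infinite places}
Let $v$ be infinite, so that $\C_v=\C$. The Riemann form of $L$ defines a hermitian norm $\|z\|$ on $\Lie A$. The pull-back of $L$ to $\Lie A$ has a holomorphic generator of norm $e^{-\pi\|z\|^2/2}$. An abelian subvariety $B$ has volume $h^0(B,L)$ for this norm.

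\begin{lemma}\label{arch}
There is a continuous homomorphism $\ell_v\colon G(\C)\to\C^d$ which is the identity on $U$, vanishes on $G^{\sa}$ and satisfies $|\ell_v-u_v|\le c_v$. There is also a holomorphic homomorphism $\sigma\colon\Lie A\to G(\C)$ lifting $\exp_A$ such that
\[|\ell_v(\sigma(z))|\le10c_v^3\|z\|.\]
\end{lemma}
\begin{proof}
By \ref{local}(b) the limit $\ell_v(x)=\lim2^{-e}u_v(2^ex)$ exists, is additive and lies within $c_v$ of $u_v(x)$. It is the identity on $U$. Since it is locally bounded, $\ell_v\circ\exp_G$ is $\R$-linear. Thus $\ell_v$ is continuous and kills compact subgroups.

Write $\ell_v\circ\exp_G=\ell'+\ell''$ with $\ell'$ linear and $\ell''$ antilinear. As $\ell'$ is the identity on $\Lie U$, its kernel maps isomorphically onto $\Lie A$. Let $\sigma$ be the restriction of $\exp_G$ to this kernel. Then $\ell_v\circ\sigma$ is antilinear.

By \ref{local}(a) and (c),
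\begin{equation}\label{near}
\|f_i(x)-\ell_v(x)\theta_i(\pi x)\|\le2c_v^2.
\end{equation}
Choose $i$ with $\|\theta_i(0)\|\ge c_v^{-1}$, and regard $f_i\circ\sigma$ and $\theta_i$ as holomorphic functions on $\Lie A$. If $\|z\|=1$, the function
\[\zeta\mapsto f_i(\sigma(\zeta z))-\bar\zeta\,\ell_v(\sigma(z))\,\theta_i(\zeta z)\]
is bounded by $2c_v^2e^{\pi/2}\le10c_v^2$ on the unit circle. Its Fourier coefficient of index $-1$ is $-\ell_v(\sigma(z))\theta_i(0)$, and the estimate follows.
\end{proof}

Let $\rho_v$ be the least norm of a non-zero period of $A$. Masser's matrix lemma, in the form \cite[Th\'eor\`eme 1.1]{GR}, states that
\[\sum_{v\mid\infty}\rho_v^{-2}\le14\max(1,h_F(A),\log\deg_LA),\]
where $h_F$ is the stable Faltings height. The comparison of $h_F$ with a height on the moduli space \cite[\S3]{Fa} gives $h_F(A)\ll h(s)$. Hence there is a constant $C_1$ such that
\begin{equation}\label{half}
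\text{the $v\mid\infty$ with $\rho_v^{-2}\le C_1h(s)$ have total weight at least $1/2$.}
\end{equation}

\section{Small points}\label{secsmall}
For $y\in G(\Qb)$ and real $N\ge1$ put
\[h_N(y)=h(s)+N^2\hat h(\pi y)+\sum_{v\mid\infty}\log^+\big(N|\ell_v(y)|\big)+\sum_{v\nmid\infty}\log\mu_v(y).\]
This quantity controls the first $N$ multiples of $y$ simultaneously. We shall see that it cannot be much smaller than $\log N$ unless one of them lies in $G^{\sa}$.

Put $\kappa=3^gg!$ and $w=24(n+1)$. Fix an integer $j$ with $2^j\ge6^we^{2\pi}$, and put $k=2\kappa j^n$. For an integer $m>0$ with $m^2\ge k$, to be chosen later, set
\[E=m^2+k,\qquad\delta=E^{-1/2}.\]
Then $E\le2m^2$ and $\delta\le1/6$.

\subsection{A Schwarz lemma}
Fix an infinite place $v$ and an abelian subvariety $B\subseteq A$, and put $G_B=\pi^{-1}(B)$. The map $(\pi,\ell_v)$ identifies $G_B(\C)$ with $B(\C)\times\C^d$ as a real Lie group. For a holomorphic section $F$ of $\pi^*L^E$ on $G_B(\C)$ put
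\[|F|_R=\max\{\|F(x)\|:|\ell_v(x)|\le R\}.\]

\begin{lemma}\label{schwarz}
Suppose that $\rho_v\ge\delta$, and let $\beta\ge10c_v^3$. Then
\[|F|_{\beta\delta}\le\delta^w|F|_\beta\]
for all $F$ in a subspace of codimension at most $\kappa j^nh^0(B,L^{m^2})$.
\end{lemma}
\begin{proof}
Let $b=\dim B$. Choose a maximal subset $Z$ of the flat torus $B(\C)$ whose points are at mutual distance at least $\delta$. The open balls of radius $\delta/2$ around these points are disjoint, and they are embedded because $\rho_v\ge\delta$. Comparing volumes,
\[\#Z\le b!\,(4E/\pi)^bh^0(B,L)\le\kappa\,h^0(B,L^{m^2}).\]
Lift $Z$ to $\ker\ell_v$, and require $F$ to vanish to order at least $j$ at each lifted point. This imposes at most $j^n\#Z$ linear conditions.

Let $F\ne0$ satisfy them, and let $|\ell_v(x)|\le\beta\delta$. By the maximality of $Z$ we can write $x=x_0+\sigma(z)+t$, where $x_0$ is a lifted point, $z\in\Lie B$ has norm at most $\delta$, and $t\in U$. Applying $\ell_v$ and using \ref{arch}, we get $|t|\le2\beta\delta$. The holomorphic curve
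\[x(\zeta)=x_0+\sigma(\zeta z)+\zeta t\]
therefore satisfies $|\ell_v(x(\zeta))|\le6\beta\delta$ for $|\zeta|\le2$. The curvature of $L$ is translation invariant, so
\[\|F(x(\zeta))\|=|\varphi(\zeta)|\,e^{-\pi E\|z\|^2|\zeta|^2/2}\]
for an entire function $\varphi$ vanishing to order at least $j$ at $0$. As $E\|z\|^2\le1$, the ordinary Schwarz lemma gives $\|F(x)\|\le2^{-j}e^{2\pi}|F|_{6\beta\delta}$. Thus
\[|F|_{\beta\delta}\le6^{-w}|F|_{6\beta\delta}.\]

Finally, $\log|F|_R$ is a convex function of $\log R$. To see this, apply Hadamard's three circles theorem to $\zeta\mapsto F(x'+\zeta t')$, which takes values in a fixed hermitian line. Then take the supremum over $x'\in G_B(\C)\cap\ker\ell_v$ and $t'\in U$ with $|t'|\le1$. The mean slope of this convex function between $\beta\delta$ and $6\beta\delta$ is at least $w$. So is its mean slope between $\beta\delta$ and $\beta$.
\end{proof}

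\subsection{The determinant}\label{secdet}
Let $\bar G=(G\times\mathbb P^d)/U$ be Serre's compactification \cite{Se}. It is a $\mathbb P^d$-bundle over $A$ on which $G$ acts. Let $D=\bar G\setminus G$ be the hyperplane at infinity. The $\theta_i$ and the components of the $f_i$ generate the relatively ample bundle $\mathcal N=\cO(D)\otimes\pi^*L$. Hence $\mathcal M=\mathcal N\otimes\pi^*L$ is ample.

The degree of a subvariety of $G$ means the $\mathcal M$-degree of its closure. The number $\deg G$ does not depend on $s$. If $H\subseteq G$ is a connected algebraic subgroup and $B=\pi(H)$ has dimension $b$, then
\begin{equation}\label{degB}
\deg H\ge(\pi^*L)^b\cdot\mathcal N^{\dim H-b}\cdot\bar H=L^b\cdot B\ge h^0(B,L).
\end{equation}

\begin{propose}\label{det}
There is a constant $C_2$ with the following property. Let $M\ge1$, $N\ge M\sqrt E$ and $y\in G(\Qb)$, and suppose that $\log E>C_2h_N(y)$. Let $H\subseteq G$ be a connected algebraic subgroup of degree at most $E^{n+1}$ which is not an abelian variety. Then some non-zero section of $\mathcal N^k\otimes\pi^*L^{m^2}$ on $\bar H$ vanishes on
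\[\Sigma=H\cap\{ay:a\in\Z,\ |a|\le M\}.\]
\end{propose}
\begin{proof}
Put $B=\pi(H)$. Since $H$ is not an abelian variety, $H\cap U$ is a non-zero linear subspace. Choose $\theta=\theta_i$ with $\theta(0)\ne0$. Let $f$ be a component of $f_i$ belonging to a coordinate of $U$ that does not vanish on $H\cap U$. By \ref{theta}, applied to $[m]^*\theta|_B$, the space $H^0(B,L^{m^2})$ has a basis $(\vartheta_\nu)$ with $\sup\|\vartheta_\nu\|_v\le c_v$ for all $v$. Let $F_1,\dots,F_J$ be the sections
\[f^\alpha\theta^{k-\alpha}\vartheta_\nu\qquad(0\le\alpha\le k)\]
of $\mathcal N^k\otimes\pi^*L^{m^2}$ on the closure of $G_B$. They are linearly independent on $H$, because $f/\theta$ is non-constant on the general fibre of $H\to B$. By \eqref{degB},
\[J=(k+1)\,h^0(B,L^{m^2})\le E^{2n+1}.\]

Suppose that no non-trivial combination of them vanishes on $\Sigma$. Then there are $y_1,\dots,y_J\in\Sigma$ such that
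\[\Delta=\det\big(F_a(y_b)\big)\in\bigotimes_bL^E_{\pi y_b}\]
is non-zero. By the formula for $\hat h$,
\begin{equation}\label{product}
\sum_v\log\|\Delta\|_v=-E\sum_b\hat h(\pi y_b)\ge-JN^2\hat h(\pi y).
\end{equation}

Let $v$ be finite. By \ref{local} and \ref{finite} we have $\|f(y_b)\|_v\le\mu_v(y)^2$. Hence
\[\|\Delta\|_v\le\mu_v(y)^{(2k+1)J}.\]

Let $v$ be infinite, and put $\beta_v=\max(10c_v^3,N|\ell_v(y)|)$. Then $|\ell_v(y_b)|\le\beta_v\delta$. By \eqref{near} we have $\|f(x)\|\le\beta_v^2$ whenever $|\ell_v(x)|\le\beta_v$. Thus $|F_a|_{\beta_v}\le\beta_v^{2k+1}$, and
\[\|\Delta\|_v\le(J\beta_v^{2k+1})^J.\]

Suppose moreover that $\rho_v\ge\delta$. By the choice of $k$, the conclusion of \ref{schwarz} holds on a subspace of dimension at least $J/2$ of the complex span of the $F_a$. After a unitary transformation of the rows, at least $J/2$ of the rows come from this subspace. The transformation preserves $\|\Delta\|_v$, and each new row $F$ has $|F|_{\beta_v}\le\sqrt J\beta_v^{2k+1}$. Therefore
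\[\|\Delta\|_v\le(J^{3/2}\beta_v^{2k+1})^J\,\delta^{wJ/2}.\]
If $C_2\ge C_1$, then $E\ge C_1h(s)$. By \eqref{half}, the last bound then holds at places of total weight at least $1/2$.

Inserting these bounds in \eqref{product} and dividing by $J$, we find
\[\frac w8\log E\le\frac32\log J+N^2\hat h(\pi y)+(2k+1)\Big(\sum_{v\mid\infty}\log\beta_v+\sum_{v\nmid\infty}\log\mu_v(y)\Big).\]
Here $w/8=3n+3$ and $\frac32\log J\le(3n+2)\log E$. The remaining terms are $\ll h_N(y)$. So $\log E\ll h_N(y)$, which is a contradiction when $C_2$ is large.
\end{proof}

\subsection{Descent to an abelian subvariety}
The height of $H$ plays no role in \ref{det}. We can therefore apply it repeatedly.

\begin{propose}\label{key}
There is a constant $C_3$ such that, if $\log N\ge C_3h_N(y)$, then $qy\in G^{\sa}$ for some integer $q$ with $1\le q\le N$.
\end{propose}
\begin{proof}
Take the least $m$ with $m^2\ge k$, $E\ge\deg G$ and $\log E>C_2h_N(y)$. Then $\log E\ll h_N(y)$. Put $Q=E^{n+1}$ and $M=nQ^2$. If $C_3$ is large, then $N\ge M\sqrt E$.

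Write $\sz(H)=E^{\dim H}\deg H$. Consider the pairs $(H,q)$, with $H\subseteq G$ a connected algebraic subgroup and $q\ge1$ an integer, such that
\[qy\in H,\qquad q\,\sz(H)\le Q.\]
The pair $(G,1)$ is one of them. Choose one with $\dim H$ minimal.

If $H$ were not an abelian variety, \ref{det} would give a non-zero section on $\bar H$ vanishing at $aqy$ for $0\le a\le nQ$. The zero estimate \ref{zero} would then give a connected $H'\subsetneq H$ and $q'\ge1$ with $q'qy\in H'$ and $q'\sz(H')\le\sz(H)$. This contradicts the minimality. Hence $H\subseteq G^{\sa}$, and $q\le Q\le N$.
\end{proof}

\section{Linear relations}

\subsection{The main theorem}
We pass from one point to several by the geometry of numbers, as in \cite{Ma}.

\begin{thm}\label{main}
Let $\cG\to S$ be a family of groups, $h$ a height on $\cG$, and $r\ge1$. There is a constant $C$ such that, for all $s\in S(\Qb)$ and all $x_1,\dots,x_r\in\cG_s(\Qb)$, the lattice
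\[\Lambda=\Big\{a\in\Z^r:\sum a_ix_i\in\cG_s^{\sa}\Big\}\]
has a basis of vectors of length at most $\exp\big(C\max_ih(x_i)\big)$.
\end{thm}
\begin{proof}
By noetherian induction on $S$ and \ref{reduce}, we may assume that the family is standard. Put $T=\max h(x_i)$ and $x(a)=\sum a_ix_i$. Implied constants may now depend on $r$.

Let $N\ge1$, and let $a\in\Z^r$ be at euclidean distance at most $1/N$ from $\Lambda_\R$. Write $a=a'+\varepsilon$, where $a'\in\Lambda_\Q$ is the orthogonal projection of $a$. Choose an integer $b\ge1$ with $ba'\in\Lambda$, and a point $z\in G^{\sa}(\Qb)$ with $bz=x(ba')$. Put $y=x(a)-z$. Then $by=x(b\varepsilon)$ and $|\varepsilon_i|\le1/N$, so
\[N\hat h(\pi y)^{1/2}\le\sum_i\hat h(\pi x_i)^{1/2},\qquad N|\ell_v(y)|\le\sum_i|\ell_v(x_i)|\quad(v\mid\infty).\]
At finite places \ref{finite} gives $\mu_v(y)\le\max_i\mu_v(x_i)$. By \eqref{global} and \ref{arch} we conclude that $h_N(y)\le C_4T$, with $C_4$ depending only on $r$, the family and the heights.

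Now take $N=\exp(C_3C_4T)$. By \ref{key}, every $a\in\Z^r$ within $1/N$ of $\Lambda_\R$ satisfies $qa\in\Lambda$ for some $1\le q\le N$.

Let $\Lambda'=\Z^r\cap\Lambda_\R$. Every element of $\Lambda'/\Lambda$ has order at most $N$, so $[\Lambda':\Lambda]\le N^r$. Moreover, the orthogonal projection of $\Z^r$ to $\Lambda_\R^\perp$ is a lattice with no non-zero vector of length at most $1/N$. By Minkowski's theorem its covolume is $\gg N^{-r}$. This covolume is the inverse of that of $\Lambda'$. Hence $\Lambda$ has covolume $\ll N^{2r}$.

The product of the lengths of the vectors in a reduced basis of $\Lambda$ is therefore $\ll N^{2r}$. Each length is at least $1$, and the theorem follows.
\end{proof}

\begin{remark}\label{optimal}
The points $1$ and $q$ of $\Ga$ show that the bound has to be exponential in the logarithmic height. Further, $G^{\sa}$ cannot be replaced by an algebraic subgroup that does not contain it. Indeed, the torsion points of $G^{\sa}$ have bounded height, and their orders modulo such a subgroup are unbounded.
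\end{remark}

\subsection{Torsion points and subgroups of finite rank}

\begin{cor}\label{torsion}
Let $G$ be a connected commutative algebraic group over $\Qb$. If $x$ is a torsion point whose image in $G/G^{\sa}$ has order $q$, then
\[1+\log q\ll h(x)\ll1+\log q,\]
with constants depending only on $G$ and $h$. In particular, a set of torsion points has bounded height if and only if its image in $G/G^{\sa}$ is finite.
\end{cor}
\begin{proof}
The lower bound is \ref{main} with $r=1$. For the upper bound, note that $G$ embeds in the product of its quotient by the maximal vector subgroup and its quotient by the maximal torus. The first factor is semi-abelian, so its torsion has bounded height. We may thus assume that $G$ is standard.

At infinite places $\ell_v(x)=0$, so $|u_v(x)|_v\le c_v$. At finite places $|qu_v(x)|_v\le c_v$, by the proof of \ref{finite}. Since $\hat h(\pi x)=0$, Lemma \ref{local} shows that $[\theta:f](x)$ has Weil height at most $\log q+O(1)$. This point and $\pi x$ determine $x$.
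\end{proof}

\begin{cor}\label{count}
For a family of groups $\cG\to S$ and $r\ge0$ there is a constant $C$ with the following property. If $\Gamma\subseteq\cG_s(\Qb)$ is a subgroup with $\dim_\Q(\Gamma\otimes\Q)\le r$ and $T\ge1$, then the points of $\Gamma$ of height at most $T$ lie in at most $e^{CT}$ cosets of $\cG_s^{\sa}$.
\end{cor}
\begin{proof}
Among these points choose a maximal system $x_1,\dots,x_t$ that is independent modulo $\cG_s^{\sa}$. Then $t\le r$. By \ref{main}, each of the points $x$ satisfies a congruence $a_0x\equiv\sum a_ix_i$ with $a_0\ne0$ and all $\log^+|a_i|\ll T$. Such a congruence has at most $|a_0|^{2\dim\cG_s}$ solutions modulo $\cG_s^{\sa}$.
\end{proof}

\subsection{Logarithmic differentials}
Let $\cC\to S$ be a smooth projective family of connected curves over an irreducible variety. Let $P_0,\dots,P_e$ be disjoint sections, and let $\mathfrak m$ be a positive multiple of $\sum P_i$. Take sections $\omega_1,\dots,\omega_t$ of $\Omega^1_{\cC/S}(\mathfrak m)$. For a geometric point $s$ put
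\[\Lambda_s=\Big\{a\in\Z^t:\sum a_i\omega_{i,s}=d\varphi/\varphi\text{ for some rational function $\varphi\ne0$ on $\cC_s$}\Big\}.\]

\begin{propose}\label{abel}
There is a constant $C$ such that, for $s\in S(\Qb)$, the lattice $\Lambda_s$ has a basis for which $|a|$ and $\deg\varphi$ are at most $e^{Ch(s)}$. Outside a sparse set, $\Lambda_s$ equals the lattice at the geometric generic point.
\end{propose}
\begin{proof}
The group $\Pic^\natural$ of line bundles of degree zero with a connection is the universal vector extension of the Jacobian \cite{MM}. Let $\mathcal P\to S$ be its push-out along $H^0(\Omega^1)\subseteq H^0(\Omega^1(\mathfrak m))$. Its geometric points are the line bundles of degree zero with a connection whose poles are bounded by $\mathfrak m$. For simple poles this is the group used in \cite[\S2.6]{BVS}.

We claim that $\mathcal P_s^{\sa}=0$. This subgroup is an abelian variety $B$. It lies in $\Pic^\natural_s$, since $\mathcal P_s/\Pic^\natural_s$ is a vector group. It maps isomorphically onto a subvariety of the Jacobian $A$, over which the universal extension then splits. So the restriction $H^1(A,\cO)\to H^1(B,\cO)$ is zero. It is also surjective, and $B=0$.

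Consider the sections $x_i=(\cO,d+\omega_i)$ and $p_l=(\cO(P_l-P_0),d)$ of $\mathcal P$, where $1\le l\le e$. The relation $\sum a_ix_i+\sum b_lp_l=0$ holds at $s$ exactly when there is a function $\varphi$ with
\[\sum a_i\omega_{i,s}=d\varphi/\varphi,\qquad\operatorname{div}\varphi=\sum b_l(P_l-P_0).\]
The first equation implies the second for suitable $b_l$. So $\Lambda_s$ is the projection of the lattice of these relations, and \ref{main} gives the first assertion.

A generic relation holds at every $s$. For $h(s)\le T$, the relations at $s$ are generated by vectors from a finite set depending only on $T$. Each of these vectors which is not a generic relation is a relation only on a proper closed subset. This proves the second assertion.
\end{proof}

\begin{example}
Let $D\in\Qb[z]$ be squarefree of degree $2g+2$, and let $p\in\Qb[z]$ have degree at most $g$. Abel's problem asks whether $\int p\,dz/\sqrt D=\frac1a\log\varphi$ for some integer $a\ge1$ and some $\varphi\in\Qb(z,\sqrt D)$. If so, the least $a$ is at most $e^{Ch(p,D)}$, where $C$ depends only on $g$.
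\end{example}

\section{Differential Galois groups}
Let $S$ be irreducible, and let $\mathbf k$ be an algebraic closure of its function field. Consider a system $Y'=\Phi Y$, where $\Phi$ is an $r\times r$ matrix over $\Qb(S)(z)$. Fix $z_0\in\Qb$ which is not a pole of $\Phi$. Galois groups are realized in $\GL_r$ by means of the fundamental matrix that equals $1$ at $z_0$. We refer to \cite{PS} for Picard--Vessiot theory.

Let $H\subseteq\GL_r(\mathbf k)$ be the Galois group over $\mathbf k(z)$. After shrinking $S$, it extends to a closed subgroup scheme $\cH\subseteq\GL_{r,S}$ whose fibres have the same dimension and the same number of components as $H$. We may also assume that each specialization $\Phi_s$ is defined and has no pole at $z_0$. Let $\Gal_s$ be its Galois group over $\Qb(z)$.

The division of the argument into a unipotent and a toric part follows \cite{Hr} and \cite{FW}. The new input is \ref{abel}.

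\subsection{Submodules of rank one}
A representation $W$ of $\GL_r$ gives a system on $W$. Each of its differential submodules of rank one is spanned by a polynomial vector $\xi(z)$ with $\xi(z_0)\ne0$. Evaluation at $z_0$ identifies these submodules with the lines in $W$ that are stable under the Galois group. We bound their degrees by the classical argument based on Fuchs's relation.

\begin{lemma}\label{fuchs}
Fix $W$. After shrinking $S$, the following holds for every $T$. The submodules of rank one of the system on $W$, at all points $s$ with $h(s)\le T$, are spanned by polynomial vectors of bounded degree.
\end{lemma}
\begin{proof}
By the cyclic vector lemma, the generic system is equivalent to a scalar equation $\mathcal Dy=0$. We may assume that the equivalence specializes at every $s$, and that the singular points, among which we count $\infty$, are given by disjoint sections. A submodule of rank one at $s$ comes from a solution $y\neq0$ of $\mathcal D_sy=0$ with $y'/y\in\Qb(z)$. It suffices to bound the degree of $y'/y$.

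Let $P$ be a singular point with standard local parameter $\tau$, and put $\partial=\tau\,d/d\tau$. Write the equation as a monic operator $\mathcal D_P(\partial)$, and write
\[\partial y/y=\epsilon_P+O(\tau),\qquad\epsilon_P\in\Qb[\tau^{-1}].\]
Then $\epsilon_P$ is a generalized exponent: $0$ is a root of the indicial polynomial of $\mathcal D_P(\partial+\epsilon_P)$. An operator has finitely many generalized exponents, and their pole orders are bounded by those of its coefficients (see \cite{Ho}, or \cite[\S4.1]{PS}).

Since the operator is monic, its indicial polynomial is read off from its finitely many terms of non-positive degree in $\tau$. So the pairs consisting of a point $s$ and a generalized exponent at $P$ form a constructible set with finite fibres over $S$. It follows that $h(\epsilon_P)\ll h(s)$.

Away from the singular points, $dy/y$ has only simple poles, with positive integer residues. Let $\nu$ be the sum of these residues. By the residue theorem, $-\nu$ is the sum of the constant terms of the $\epsilon_P$. As $\nu$ is an integer, $\log^+\nu\ll h(s)$. This bounds the polar divisor of $dy/y$.
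\end{proof}

\subsection{Specialization}
For a linear algebraic group $H$, let $H^u$ be the subgroup generated by the unipotent elements. It is closed, connected and normal, and $H^0/H^u$ is a torus. The Levi decomposition shows that $\Lie H^u$ is spanned by nilpotent matrices.

\begin{thm}\label{special}
The set of $s\in S(\Qb)$ with $\Gal_s\ne\cH_s$ is sparse.
\end{thm}
\begin{proof}
We shrink $S$ whenever needed. By Chevalley's theorem, $H$ is the stabilizer of a line in a representation of $\GL_r$. This line comes from a submodule of rank one. Both facts spread out, so $\Gal_s\subseteq\cH_s$ for all $s$.

\emph{The unipotent part.} Let $W$ be the representation of \ref{envelope}. Fix $T$, and let $b$ be the degree bound given by \ref{fuchs}. Consider the pairs $(s,\xi)$ such that:
\begin{itemize}
\item $\xi$ is a polynomial vector of degree at most $b$ spanning a submodule at $s$;
\item $\xi(z_0)$ spans a line which is not stable under $\cH_s$.
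\end{itemize}
These pairs form a constructible set with empty geometric generic fibre, so its image in $S$ is not dense. Thus, outside a sparse set, every $\Gal_s$-stable line in $W$ is $\cH_s$-stable. By \ref{envelope} we then have $\Gal_s^u=\cH_s^u$. A basis of $\Lie H^u$ consisting of nilpotent matrices specializes to independent nilpotent elements of $\Lie\cH_s$. Hence
\begin{equation}\label{unip}
\dim\Gal_s^u\ge\dim H^u
\end{equation}
outside a sparse set.

\emph{The toric part.} In the generic Picard--Vessiot field, the fixed field of $H^0$ is the function field of a curve $C$ over $\mathbf k$. Its degree over $\mathbf k(z)$ is $e=[H:H^0]$. The fixed field of $H^u$ is generated over $\mathbf k(C)$ by $t=\dim H/H^u$ algebraically independent elements $y_i$ such that the $\omega_i=dy_i/y_i$ are rational differentials on $C$. No non-trivial integer combination of the $\omega_i$ is logarithmic.

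The differential modules $\mathbf k(C)$ and $\mathbf k(C)y_i$ have finite dimension over $\mathbf k(z)$ and lie in the Picard--Vessiot field. They are therefore subquotients of systems attached to representations of $\GL_r$. Spread out these presentations together with $C$, its map to $\mathbb P^1$ and the $\omega_i$. We obtain a family $\cC$ as in \ref{abel}. Outside a sparse set, no non-trivial integer combination of the $\omega_{i,s}$ is logarithmic.

Let $\mathbb L$ be the Picard--Vessiot field at such a point $s$. It trivializes the specialized modules. In particular, the \'etale algebra $\mathbb L\otimes_{\Qb(z)}\Qb(\cC_s)$ has $e$ independent constants. So it splits, and $\Qb(\cC_s)$ embeds in $\mathbb L$. It follows that $\Gal_s$ has at least $e$ components.

The modules of rank one over $\Qb(\cC_s)$ defined by the $\omega_{i,s}$ also become trivial over $\mathbb L$, being quotients of trivial modules. Hence there are $\eta_i\in\mathbb L^*$ with $d\eta_i/\eta_i=\omega_{i,s}$. No non-trivial monomial in the $\eta_i$ lies in $\Qb(\cC_s)$. By the Kolchin--Ostrowski theorem they are algebraically independent over this field.

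The connected group $\Gal_s^u$ fixes $\Qb(\cC_s)$. It acts on each $\eta_i$ through a character, which must be trivial. Its fixed field therefore has transcendence degree at least $t$ over $\Qb(z)$. With \eqref{unip} we get
\[\dim\Gal_s\ge\dim H^u+t=\dim\cH_s.\]
So $\Gal_s$ contains $\cH_s^0$ and has at least as many components as $\cH_s$. The two groups coincide.
\end{proof}

\begin{remark}
The equation $zy'=sy$ shows that the exceptional set itself may be dense. On the other hand, if $S$ is a torus, the theorem gives the generic group at all torsion points outside a proper closed subset. It also shows that, if the generic equation has no basis of algebraic (resp.\ Liouvillian) solutions, then the parameters at which there is such a basis form a sparse set.
\end{remark}

\begin{cor}\label{bounded}
For all $r$, $e$ and $T$ there is a number $b$ with the following property. Let $\Phi$ be an $r\times r$ matrix whose entries are quotients of polynomials of degree at most $e$, with algebraic coefficients of height at most $T$. Then the Galois group of $Y'=\Phi Y$ over $\Qb(z)$ has degree at most $b$ as a subvariety of $\GL_r$. In particular it has at most $b$ components. If all solutions are algebraic, they generate an extension of $\Qb(z)$ of degree at most $b$.
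\end{cor}
\begin{proof}
The coefficients range over a variety. Let $S$ be an irreducible closed subset of it. The fibres of the associated group scheme $\cH$ have bounded degree. By \ref{special}, this bounds the degree of $\Gal_s$ at all points of $S$ of given bounded height outside a proper closed subset. The degree is invariant under conjugation, so it does not depend on $z_0$. Conclude by noetherian induction.
\end{proof}

\appendix
\section{}
Three known facts were used above. We give them in the form needed, with short proofs.

\subsection{Theta bases}
\begin{lemma}\label{theta}
Let $\mathcal L$ be a symmetric rigidified ample line bundle on an abelian variety $B$ over $\Qb$, with its canonical metrics, and let $\vartheta\ne0$ be a section. Then $H^0(B,\mathcal L)$ has a basis whose elements have the same supremum norm as $\vartheta$ at every place.
\end{lemma}
\begin{proof}
The theta group acts irreducibly on $H^0(B,\mathcal L)$, see \cite[\S1]{Mu}. Each of its elements is a scalar multiple of an element of finite order. It is therefore enough to show that an element of finite order is an isometry.

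Suppose that it covers the translation by the torsion point $b$. It multiplies the metric at $v$ by $e^\gamma$, for a bounded function $\gamma$. Choose an integer $a\ge2$ with $ab=b$. Then $[a]$ commutes with the translation, and $[a]^*\mathcal L\cong\mathcal L^{a^2}$ is an isometry. So $\gamma(ax)-a^2\gamma(x)$ is constant. A bounded function with this property is constant. Since the element has finite order, $\gamma=0$.
\end{proof}

\subsection{A zero estimate}
The following is a simple case of the zero estimates of Masser--W\"ustholz and Philippon, see \cite{Ph}. We keep the notation of \S\ref{secdet} and write $\sz(V)=E^{\dim V}\deg V$.

\begin{lemma}\label{zero}
Let $H\subseteq G$ be a connected algebraic subgroup, let $Q\ge\sz(H)$ be an integer, and let $y\in H$. Suppose that a non-zero section $F$ of $\mathcal N^k\otimes\pi^*L^{m^2}$ on $\bar H$ vanishes at $ay$ for $0\le a\le nQ$. Then there are a connected algebraic subgroup $H'\subsetneq H$ and an integer $q\ge1$ such that $qy\in H'$ and $q\,\sz(H')\le\sz(H)$.
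\end{lemma}
\begin{proof}
Let $Z\subset H$ be the zero set of $F$. For $0\le i\le n$ put $Z_i=\bigcap_{0\le a\le iQ}(Z-ay)$. These sets decrease, contain $0$ and have dimension less than $n$. Hence $\dim Z_i=\dim Z_{i+1}$ for some $i$. Let $V$ be a component of $Z_{i+1}$ of this dimension. Let $H'\ne H$ be the identity component of its stabilizer in $H$.

The set $Y=\{x\in H:V+x\subseteq Z_i\}$ contains $0,y,\dots,Qy$. For $x\in Y$, the variety $V+x$ is a component of $Z_i$. So $Y$ is the union of a finite number $\nu$ of cosets of $H'$. It is also an intersection of translates of $Z$.

The class $E\mathcal M-\operatorname{div}F$ is nef on $\bar H$, and translation does not change numerical classes. Thus, when an irreducible subvariety of $\bar H$ is cut by a translate of $\operatorname{div}F$, the sizes of the components add up to at most its own size. Cutting repeatedly, we obtain $\nu\,\sz(H')\le\sz(H)\le Q$. Two of the points $0,y,\dots,\nu y$ lie in the same coset of $H'$, which gives $q\le\nu$.
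\end{proof}

\subsection{Unipotent elements}
\begin{lemma}\label{envelope}
There is a representation $W$ of $\GL_r$ over $\Qb$ with the following property. Let $H_1\subseteq H_2\subseteq\GL_r$ be algebraic subgroups such that every $H_1$-stable line in $W$ is $H_2$-stable. Then $H_1$ contains all unipotent elements of $H_2$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 3.1]{AMP}, which sharpens a result of \cite{Hr}. It provides a torus $T$ such that $H_3=T\cdot H_1$ is an algebraic subgroup defined by polynomials of degree at most $(4r)^{3r^2}$. The variety $H_3/H_1$ is homogeneous under $T$, so it admits no non-constant map from $\mathbb A^1$. Hence $H_1$ contains all unipotent elements of $H_3$.

Let $V$ be the space of polynomials of degree at most $(4r)^{3r^2}$ in the matrix entries, and let $W$ be its exterior algebra. The group $H_3$ is the stabilizer of the subspace of $V$ vanishing on $H_3$, and so it is the stabilizer of a line in $W$. This line is $H_1$-stable. Therefore $H_2\subseteq H_3$.
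\end{proof}

\begin{thebibliography}{99}
\bibitem{AMP} E. Amzallag, A. Minchenko and G. Pogudin, Degree bound for toric envelope of a linear algebraic group, \emph{Math. Comp.} 91 (2022); arXiv:1809.06489.
\bibitem{BVS} L. Barbieri-Viale and V. Srinivas, \emph{Albanese and Picard 1-motives}, M\'em. Soc. Math. Fr. 87 (2001).
\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.
\bibitem{CL} A. Chambert-Loir, Extension universelle d'une vari\'et\'e ab\'elienne et hauteurs des points de torsion, \emph{Compositio Math.} 103 (1996), 243--267.
\bibitem{Co} P. Cohen, Heights of torsion points on commutative group varieties, \emph{Proc. London Math. Soc.} (3) 52 (1986), 427--444.
\bibitem{CMZ} P. Corvaja, D. Masser and U. Zannier, Sharpening `Manin--Mumford' for certain algebraic groups of dimension 2, \emph{Enseign. Math.} (2) 59 (2013), 225--269.
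\bibitem{Fa} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983), 349--366.
\bibitem{FW} R. Feng and M. Wibmer, Differential Galois groups, specializations and Matzat's conjecture, arXiv:2209.01581.
\bibitem{GR} \'E. Gaudron and G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, \emph{Comment. Math. Helv.} 89 (2014), 343--403.
\bibitem{Ho} M. van Hoeij, Factorization of differential operators with rational functions coefficients, \emph{J. Symbolic Comput.} 24 (1997), 537--561.
\bibitem{Hr} E. Hrushovski, Computing the Galois group of a linear differential equation, \emph{Banach Center Publ.} 58 (2002), 97--138.
\bibitem{La} M. Laurent, Sur quelques r\'esultats r\'ecents de transcendance, \emph{Ast\'erisque} 198--200 (1991), 209--230.
\bibitem{Ma} D. Masser, Linear relations on algebraic groups, in \emph{New advances in transcendence theory}, Cambridge Univ. Press, 1988, 248--262.
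\bibitem{MM} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.
\bibitem{Mo} S. Mochizuki, A survey of the Hodge--Arakelov theory of elliptic curves I, \emph{Proc. Sympos. Pure Math.} 70 (2002), 533--569.
\bibitem{Mu} D. Mumford, On the equations defining abelian varieties I, \emph{Invent. Math.} 1 (1966), 287--354.
\bibitem{Ph} P. Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986), 355--383.
\bibitem{PS} M. van der Put and M. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.
\bibitem{Se} J.-P. Serre, Quelques propri\'et\'es des groupes alg\'ebriques commutatifs, \emph{Ast\'erisque} 69--70 (1979), 191--202.
\bibitem{Za} U. Zannier, Elementary integration of differentials in families and conjectures of Pink, \emph{Proceedings of the ICM, Seoul 2014}, Vol. II.
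\end{thebibliography}
\end{document}
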